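\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hone}{\mathcal H^1}
\newcommand{\Cone}{\mathcal C_1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\com}{\mathfrak c}
\newcommand{\pp}{\mathsf p}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\title[Normal operators modulo the trace class]
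{Diagonalization and the Kato--Rosenblum theorem\\
for normal operators modulo the trace class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
We prove that a normal operator is the sum of a diagonal operator and a trace class operator if and only if its spectral measure is carried by a set of zero length. The same holds for commuting $n$-tuples of self-adjoint operators. We also prove a Kato--Rosenblum theorem for such tuples: the part that is absolutely continuous with respect to one-dimensional Hausdorff measure is preserved, up to unitary equivalence, by trace class perturbations. No rectifiability is assumed. Among tuples with a given spectrum and no isolated eigenvalues of finite multiplicity, this part is a complete invariant.

Voiculescu's quasicentral modulus for the trace class is shown to be comparable to the length of the spectral measure, counted with multiplicity. These results follow from a commutator inequality valid for every measure of linear growth, including those for which the Cauchy transform is unbounded.
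\end{abstract}
\maketitle

\section{Introduction}

The Weyl--von Neumann problem asks how small a perturbation is needed to make an operator diagonal. For one self-adjoint operator the answer is complete. Kuroda \cite{Kuroda} showed that the perturbation can be chosen in any normed ideal other than the trace class $\Cone$. For the trace class, the theorem of Kato \cite{Kato} and Rosenblum \cite{Rosenblum} says that the absolutely continuous part is an invariant, and Carey and Pincus \cite{CP} proved that it is the only obstruction to diagonalization. For a normal operator, Berg \cite{Berg} obtained diagonalization modulo compact operators, and Voiculescu \cite{V1} obtained it modulo Hilbert--Schmidt operators.

This leaves the question of which normal operators are diagonal modulo the trace class, and of what replaces the absolutely continuous part. A spectral measure carried by a set of zero length presents no obstruction. Arclength on a segment does present one. Between these cases lie measures such as length on the four-corner Cantor set, which gives no mass to any rectifiable curve and whose Cauchy transform is unbounded.

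We settle both questions, for commuting tuples of any size. The invariant is the part of the tuple that is absolutely continuous with respect to length. Rectifiability and analytic capacity play no role.

Let $\tau=(T_1,\dots,T_n)$ be a commuting tuple of bounded self-adjoint operators on a separable Hilbert space $H$, with joint spectral measure $P$ on $\R^n$. A normal operator $T_1+iT_2$ is the case $n=2$. We write $\Hone$ for one-dimensional Hausdorff measure and call it length. Let $H_s$ consist of the vectors $f$ such that $P(Z)f=f$ for some Borel set $Z$ of zero length, and put $H_c=H_s^\perp$. Both subspaces reduce $\tau$, so that
$$
 \tau=\tau_s\oplus\tau_c .
$$
We call $\tau_c$ the \emph{length-continuous part}. For $n=1$ it is the usual absolutely continuous part.

\subsection{Diagonalization modulo normed ideals}

Voiculescu \cite{V1,V2} showed that diagonalization modulo a normed ideal is governed by one number, the quasicentral modulus. For the Lorentz ideal $\mathcal C_p^-$, a covering argument shows that the modulus vanishes if the spectral measure is carried by an $\mathcal H^p$-null set. For $p>1$, David and Voiculescu \cite{DV} proved that it is positive if part of the spectral measure satisfies $\mu(B(x,r))\leq Cr^p$. Xia \cite{Xia} characterized diagonalizability modulo the Schatten classes $\mathcal C_p$ for $1<p<\infty$, and Voiculescu \cite{V3} computed the modulus on certain self-similar Cantor sets. The trace class is the endpoint $\mathcal C_1^-=\Cone$. To our knowledge the problem has remained open at this endpoint, even for the four-corner set.

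Three difficulties are specific to the trace class.

First, the usual lower bound is unavailable. The modulus is positive if there are bounded operators $X_j$ for which $\sum_j[X_j,T_j]$ is a rank one projection. The natural choice on $L^2(\mu)$ has the Riesz kernel $(y-x)/|y-x|^2$, and for $p>1$ it is enough to estimate singular values of operators of this kind. For $p=1$ one needs $L^2(\mu)$ boundedness. This fails for every nonzero atomless measure on the four-corner set, which has zero analytic capacity, see \cite{Garnett,Tolsa}.

Second, one-dimensional scattering theory does not apply. The projections of a set of positive length can be null, in which case the individual operators $T_j$ have no absolutely continuous spectrum.

Third, the measure has no regularity beyond an upper growth bound. It may be nondoubling, nearly linear over long ranges of scales, and far from linear at others. On a line the required estimate is the boundedness of the Hilbert transform, while on the four-corner set it has to come from a different source.

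That source is the relation between the $n$ commutators. If $A$ has kernel $a(x,y)$, their kernels form the vector $(x-y)a(x,y)$, which is parallel to $x-y$. On a set that is thin in the $j$th coordinate, the $j$th component is therefore small compared with the whole vector. We decompose the measure so that each step is either handled by a Hilbert transform or produces such a thin set.

\subsection{The main theorem}

A tuple is \emph{diagonal} if it has an orthonormal basis of joint eigenvectors. We write $\tau\sim\tau'$ if there is a unitary $U$ with $UT_jU^*-T_j'\in\Cone$ for all $j$.

\begin{theorem}\label{thm:main}
Let $\tau,\tau'$ be commuting $n$-tuples of bounded self-adjoint operators on separable Hilbert spaces.
\begin{enumerate}
\item[(a)] If $\tau\sim\tau'$, then $\tau_c$ and $\tau_c'$ are unitarily equivalent.
\item[(b)] The tuple $\tau$ differs from a diagonal tuple by trace class operators if and only if $P(Z)=I$ for some Borel set $Z$ with $\Hone(Z)=0$.
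\item[(c)] Suppose that the joint spectra and the joint essential spectra of $\tau$ and $\tau'$ all coincide. Then $\tau\sim\tau'$ if and only if $\tau_c$ and $\tau_c'$ are unitarily equivalent.
\end{enumerate}
\end{theorem}

The ``if'' statements in (b) and (c) are consequences of Voiculescu's theory. The new assertions are (a) and the two ``only if'' statements that it implies.

For a finite Borel measure $\mu$ on $\R^n$ with compact support, define
$$
 \theta(\mu)=\sup_{x\in\R^n,\ r>0}\frac{\mu(B(x,r))}{r},
$$
with closed balls. We also write $x_j$ for multiplication by the $j$th coordinate. For an operator $A$ between spaces of scalar or vector-valued functions in $L^2(\mu)$, let
$$
 \com(A)=\sum_{j=1}^n\|[x_j,A]\|_{\Cone}.
$$
The main estimate is the following.

\begin{theorem}\label{thm:ineq}
If $\theta(\mu)<\infty$, then every Hilbert--Schmidt operator $A$ on $L^2(\mu)$ satisfies
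\begin{equation}\label{eq:ineq}
 |\langle Af,g\rangle|\leq C\,\theta(\mu)\,\com(A)\,\|f\|_\infty\|g\|_\infty,
 \qquad f,g\in L^\infty(\mu).
\end{equation}
The constant $C$ depends only on $n$.
\end{theorem}

The growth condition is necessary, see Corollary~\ref{cor:dual}.

\subsection*{Outline of the proof}

Our starting point is the localization method of Li, Shen, Wen, Wick and Wu \cite{LSWWW}. They determine the essential norm of a singular integral by removing its Hilbert--Schmidt part away from the diagonal and keeping only its compressions to small cubes. They also recover truncations by averaging conjugates under $e^{i\xi\cdot x}$, a device found in Liaw and Treil \cite{LT}, and they identify the ambiguity on the diagonal as a multiplication operator. We carry out the localization one coordinate at a time, and we estimate everything that is removed by $\com(A)$.

To prove Theorem~\ref{thm:ineq}, we project a piece of $\mu$ to a coordinate axis and make a Calder\'on--Zygmund decomposition. This produces thin strips, which we cut into cells. We then repeat the construction in each cell with the next coordinate. The compressions of $A$ to the cells disappear in the limit, and the pairs of points separated at one step give a bounded singular integral. As in the nonhomogeneous theory of Nazarov, Treil and Volberg \cite{NTV}, we average over the position of the cuts and split the result into a cancellative part and two paraproducts. The cancellative parts sum by martingale orthogonality. For the paraproducts we use the thinness of the strips to prove a discrete Hardy inequality, Proposition~\ref{prop:hardy}.

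For Theorem~\ref{thm:main}(a), a drop in multiplicity would give an operator from $L^2(\mu;\C^{p+1})$ to $L^2(\mu;\C^p)$ that has trace class commutators and is asymptotically isometric. If the commutator kernels are nonzero at a point of the diagonal, then $\mu$ lies locally on a Lipschitz graph, and classical wave operators give a contradiction. If they vanish there, the Fourier averages and Theorem~\ref{thm:ineq} show that the operator is locally close to multiplication by a matrix, which has a null vector.

\subsection{The quasicentral modulus}

The trace class quasicentral modulus is
$$
 k_1(\tau)=\inf\ \liminf_{m\to\infty}\ \max_j\|[T_j,A_m]\|_{\Cone},
$$
where the infimum is over sequences of finite rank operators $0\leq A_m\leq I$ converging strongly to $I$. For a finite measure $\nu$, let
$$
 \ell(\nu)=\inf\{\Hone(F):F\text{ Borel},\ \nu(\R^n\setminus F)=0\}.
$$

\begin{theorem}\label{thm:modulus}
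Represent $\tau$ as multiplication by the coordinates on a finite or countable sum $\bigoplus_\alpha L^2(\nu_\alpha)$. Then
$$
 C^{-1}\sum_\alpha\ell(\nu_\alpha)\leq k_1(\tau)\leq2\sum_\alpha\ell(\nu_\alpha),
$$
where $C$ depends only on $n$ and the value $\infty$ is allowed.
\end{theorem}

If $\tau_c$ has multiplicity function $m$ with respect to length on a set $F$ of $\sigma$-finite length, this reads $k_1(\tau)\approx\int_Fm\,d\Hone$. We do not determine the best constants.

Section~\ref{sec:prelim} states the results that we quote. Sections~\ref{sec:local} and~\ref{sec:ineq} prove Theorem~\ref{thm:ineq}. Section~\ref{sec:invariance} proves Theorem~\ref{thm:main}(a), and Section~\ref{sec:length} contains the remaining proofs and an example.

\section{Densities and perturbation theorems}\label{sec:prelim}

The letter $C$ denotes constants that depend only on $n$.

\subsection{Upper densities}

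For a finite Borel measure $\nu$, let
$$
 \Theta_\nu(x)=\limsup_{r\to0^+}\frac{\nu(B(x,r))}r .
$$
By \cite[Theorem~6.9]{Mattila},
\begin{equation}\label{eq:density}
 \Hone(F)\leq Ct^{-1}\nu(F)\qquad\text{if }\Theta_\nu\geq t>0\text{ on the Borel set }F.
\end{equation}
In particular, $\{\Theta_\nu=\infty\}$ has zero length.

\begin{lemma}\label{lem:pieces}
Every Borel subset of $\{\Theta_\nu<t\}$ is a countable disjoint union of bounded Borel sets $F$ with $\theta(\nu|_F)\leq2t$.
\end{lemma}

\begin{proof}
The sets $\{x:\nu(B(x,r))\leq tr\text{ for }r\leq1/m\}$, $m\geq1$, cover $\{\Theta_\nu<t\}$. Make them disjoint, and divide the $m$th set into pieces $F$ of diameter at most $1/m$. If a ball of radius $r$ contains a point $x\in F$, its intersection with $F$ lies in $B(x,\min(2r,1/m))$ and has measure at most $2tr$.
\end{proof}

\subsection{Three quoted theorems}

We use Carleson's embedding theorem \cite[Chapter~II]{BAF} in the following form. Suppose that a finite measure $\varsigma$ on the open upper half-plane satisfies $\varsigma(I\times(0,|I|])\leq M|I|$ for every interval $I$. Then the kernel $1/(z-\overline w)$ defines an operator of norm at most $CM$ on $L^2(\varsigma)$. Indeed, this operator is a constant multiple of $JJ^*$, where $J$ embeds the Hardy space $H^2$ in $L^2(\varsigma)$.

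Pearson's theorem \cite{Pearson} states that if $S,S'$ are bounded self-adjoint operators, $S$ is absolutely continuous, and $Y$ is bounded with $S'Y-YS\in\Cone$, then $e^{itS'}Ye^{-itS}$ converges strongly as $t\to\infty$. The limit intertwines $S$ and $S'$.

The last result is the commutative trace class case of Voiculescu's theorem in \cite[Section~2]{V1}.

\begin{proposition}\label{prop:voiculescu}
A commuting tuple with $k_1(\tau)=0$ differs from a diagonal tuple by trace class operators. If $k_1(\tau)=k_1(\tau')=0$ and the joint spectra and joint essential spectra of $\tau,\tau'$ all coincide, then $\tau\sim\tau'$.
\end{proposition}

\section{Localization to adapted cells}\label{sec:local}

In this section and the next, $\mu\neq0$, $\theta(\mu)\leq1$, and $A$ is a Hilbert--Schmidt operator on $L^2(\mu)$ with kernel $a$. Thus $\mu$ has no atoms and $\mu(F)\leq\diam F$. The layer cake formula gives
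\begin{equation}\label{eq:layer}
 \int\min\Bigl(1,\frac{r^2}{|x-y|^2}\Bigr)\,d\mu(y)\leq2r,\qquad x\in\R^n,\ r>0.
\end{equation}
Let $0<q\leq1/4$ and $\Lambda=2\sqrt n\,q^{-4n}$. The parameter $q$ will be fixed in Proposition~\ref{prop:hardy}. Constants that also depend on $q$ are denoted by $C_q$.

\subsection{Cutting in one coordinate}\label{subsec:cut}

Fix a bounded Borel set $R$ with $\mu(R)>0$ and a direction $j\in\{1,\dots,n\}$. Let $\nu$ be the image of $\mu|_R$ under $x\mapsto x_j$. Let $O$ be the union of the bounded open intervals $I$ with $\nu(I)>\Lambda|I|$. This is a bounded open set. Put $\delta(s)=\dist(s,\R\setminus O)$.

A compact subset of a component $J$ of $O$ can be covered by such intervals, contained in $J$, with overlap at most two. Hence
\begin{equation}\label{eq:heavy}
 |J|\leq2\nu(J)/\Lambda .
\end{equation}
An open interval that meets $\R\setminus O$ has measure at most $\Lambda$ times its length. Therefore
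\begin{equation}\label{eq:light}
 \nu([s-r,s+r])\leq2\Lambda r\qquad\text{if }r\geq\delta(s).
\end{equation}
In particular, $\nu$ has no atoms outside $O$.

On each component $J$, let $\lambda$ be a primitive of $1/\delta$. It maps $J$ onto $\R$. Since $\delta$ is $1$-Lipschitz, points $s,t\in J$ with $|\lambda(s)-\lambda(t)|\leq1$ satisfy
\begin{equation}\label{eq:whitney}
 e^{-1}\leq\frac{\delta(t)}{\delta(s)}\leq e,\qquad
 |s-t|\leq e\,\delta(s),\qquad
 |\lambda(s)-\lambda(t)|\leq\frac{e|s-t|}{\delta(s)}.
\end{equation}

The \emph{strips} of $R$ are the sets $S=\{x\in R:x_j\in J\}$. Given $\omega\in[0,1)$, the \emph{children} of $R$ are the sets
$$
 R'=\{x\in R:x_j\in J,\ l+\omega\leq\lambda(x_j)<l+1+\omega\},
$$
where $J$ is a component of $O$ and $l\in\mathbb Z$. We discard children of measure zero. Points of $R$ with $x_j\notin O$ belong to no strip and no child. By \eqref{eq:heavy}--\eqref{eq:whitney},
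\begin{align}
 |x_j-y_j|&\leq2\mu(S)/\Lambda&&\text{for }x,y\in S,\label{eq:thin}\\
 \mu(R')&\leq6\Lambda\,\delta(x_j)&&\text{for }x\in R'.\label{eq:child}
\end{align}

Let $\Psi(s,t)=\min(1,|\lambda(s)-\lambda(t)|)$ if $s,t$ belong to the same component of $O$, and let $\Psi(s,t)=1$ otherwise. Define
$$
 I_R=\iint_{R\times R}\Psi(x_j,y_j)\,a(x,y)\,d\mu(x)\,d\mu(y).
$$
For uniformly distributed $\omega$, two points $x,y\in R$ fall in the same child with probability $1-\Psi(x_j,y_j)$. By Fubini's theorem, we can therefore fix $\omega$ so that
\begin{equation}\label{eq:step}
 \re\iint_{R\times R}a\leq\re I_R+\sum_{R'}\re\iint_{R'\times R'}a .
\end{equation}

\subsection{The filtration}

Let $\cR_0=\{\supp\mu\}$. Given $\cR_k$, cut each $R\in\cR_k$ as above in the direction $j\equiv k+1\pmod n$. Let $\cS_k$ be the family of all resulting strips and $\cR_{k+1}$ the family of all children. The members of $\cR_k$ are the \emph{cells} of generation $k$.

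Write $f_Q=\mu(Q)^{-1}\int_Qf\,d\mu$. Define $E_kf=f_R$ on each $R\in\cR_k$, and $E_kf=f$ outside these cells. These are the conditional expectations of an increasing filtration. Put $\Delta_k=E_{k+1}-E_k$.

\begin{lemma}\label{lem:diam}
Let $Q\in\cR_k\cup\cS_k$ and $l\geq n$. Every $R\in\cR_{k+l}$ contained in $Q$ satisfies
$$
 \diam R\leq q^{2l}\mu(Q).
$$
Moreover, $E_k\to I$ strongly on $L^2(\mu)$, and
\begin{equation}\label{eq:sum}
 \re\iint a\,d\mu\,d\mu\leq\sum_{k\geq0}\sum_{R\in\cR_k}|I_R|.
\end{equation}
\end{lemma}

\begin{proof}
A cell $R\in\cR_{k+n}$ contained in $Q$ lies in one strip from each of $\cS_k,\dots,\cS_{k+n-1}$. These strips are subsets of $Q$, and each direction occurs once. By \eqref{eq:thin},
$$
 \mu(R)\leq\diam R\leq2\sqrt n\,\mu(Q)/\Lambda=q^{4n}\mu(Q).
$$
Iteration gives the first assertion, because $4n\lfloor l/n\rfloor\geq2l$ for $l\geq n$. Thus the diameters of the cells tend to zero uniformly. It follows that $E_kf\to f$ for continuous $f$, and hence for all $f\in L^2(\mu)$. Since the diagonal is null for $\mu\times\mu$, we also have $\sum_{R\in\cR_k}\iint_{R\times R}|a|\to0$. Now iterate \eqref{eq:step}.
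\end{proof}

\subsection{The separated pairs}

We next express $I_R$ through the vector kernel $(x-y)a(x,y)$.

\begin{lemma}\label{lem:kernel}
For $R\in\cR_k$ and $\varepsilon>0$ there is an antisymmetric kernel $\Gamma^\varepsilon:R\times R\to\R^n$ such that
\begin{equation}\label{eq:reproduce}
 I_R=\lim_{\varepsilon\to0^+}\iint_{R\times R}\Gamma^\varepsilon(x,y)\cdot(x-y)\,a(x,y)\,d\mu\,d\mu .
\end{equation}
The kernel $|\Gamma^\varepsilon|$ defines a bounded operator on $L^2(\mu|_R)$. Uniformly in $\varepsilon$, the operator $\Gamma^\varepsilon$ satisfies
\begin{equation}\label{eq:smooth}
 \|\Gamma^\varepsilon\|\leq C_q,\qquad
 \|(I-E_{k+l})\Gamma^\varepsilon\|\leq C_q\,q^l\quad(l\geq0).
\end{equation}
\end{lemma}

\begin{proof}
Use the notation of Section~\ref{subsec:cut}. Write $s=x_j$, $t=y_j$, $d=|s-t|$ and $D=\delta(s)+\delta(t)$. Define
$$
 h_\varepsilon=\frac{s-t}{d^2+(D+\varepsilon)^2},\qquad
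 \pp=\frac D{d^2+D^2},\qquad
 \rho=\Psi(s,t)-\frac{d^2}{d^2+D^2},
$$
with $\pp=\rho=0$ when $D=0$. With $\mathbf e_j$ the $j$th coordinate vector, let
$$
 \Gamma^\varepsilon(x,y)=h_\varepsilon\,\mathbf e_j+\rho\,\frac{x-y}{|x-y|^2}\quad(x\neq y),\qquad \Gamma^\varepsilon(x,x)=0.
$$
Then $\Gamma^\varepsilon(x,y)\cdot(x-y)$ is uniformly bounded, and it tends to $\Psi(s,t)$ unless $x=y$ or $s=t\notin O$. These exceptional pairs form a null set, which proves \eqref{eq:reproduce}.

\emph{Step 1: the kernels $h_\varepsilon$ and $\pp$.} Put $z(s)=s+i(\delta(s)+\varepsilon/2)$. If $z(s)\in I\times(0,|I|]$ for some $s$, then $\delta(s)\leq|I|$, and \eqref{eq:light} gives $\nu(I)\leq2\Lambda|I|$. Carleson's theorem thus applies to the image of $\nu$ under $z$. The kernel
$$
 \frac1{z(s)-\overline{z(t)}}=\frac{(s-t)-i(D+\varepsilon)}{d^2+(D+\varepsilon)^2}
$$
has operator norm at most $C\Lambda$ on $L^2(\nu)$, and so do its real and imaginary parts. The real part is $h_\varepsilon$. Fatou's lemma, applied to the imaginary part, gives the same bound for $\pp$. Both kernels depend only on $x_j,y_j$, so these bounds also hold on $L^2(\mu|_R)$.

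\emph{Step 2: pointwise estimates.} We claim that
\begin{equation}\label{eq:pointwise}
 |\rho|\leq Cd\,\pp,\qquad |\partial_s\rho|\leq C\pp,\qquad |\partial_sh_\varepsilon|\leq C\pp/\delta(s).
\end{equation}
The last two estimates are for almost every $s\in O$, where the functions are locally Lipschitz.

Suppose that $D>0$. If $\Psi(s,t)<1$, then \eqref{eq:whitney} gives $D\approx\delta(s)$, $d\leq eD$, $\pp\approx1/D$ and $\Psi\leq Cd/D$. Hence $|\rho|\leq Cd/D\leq Cd\,\pp$. If $\Psi(s,t)=1$, then $\rho=D\pp$. In this case $d\geq D/4$, because $d<\max(\delta(s),\delta(t))/2$ would put $s,t$ in one component with $|\lambda(s)-\lambda(t)|<1$. This proves the first estimate.

Where $\Psi<1$, we have $|\partial_s\Psi|\leq1/\delta(s)\leq C\pp$. Where $\Psi=1$, the derivative vanishes almost everywhere. Since $|\partial_sD|\leq1$,
$$
 \Bigl|\partial_s\frac{d^2}{d^2+D^2}\Bigr|\leq\frac{2dD(D+d)}{(d^2+D^2)^2}\leq C\pp,
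 \qquad |\partial_sh_\varepsilon|\leq\frac C{d^2+D^2}\leq\frac{C\pp}{\delta(s)}.
$$
This gives \eqref{eq:pointwise}. In particular, $|\Gamma^\varepsilon-h_\varepsilon\mathbf e_j|\leq C\pp$. Since $h_\varepsilon$ is a bounded function, Step~1 proves the assertion about $|\Gamma^\varepsilon|$ and the first bound in \eqref{eq:smooth}.

\emph{Step 3: oscillation on small cells.} Let $0<\gamma\leq1/4$, $s=x_j\in O$ and $|x-x'|\leq\gamma^2\delta(s)$. Along the segment from $x$ to $x'$, the functions $\delta$ and $\pp(\cdot,t)$ change by bounded factors. If $|x-y|\geq\gamma\delta(s)$, then by \eqref{eq:pointwise} the Lipschitz constant of $\Gamma^\varepsilon(\cdot,y)$ on this segment is at most
$$
 C\pp(s,t)\Bigl(\frac1{\delta(s)}+\frac1{|x-y|}\Bigr)\leq\frac{C\pp(s,t)}{\gamma\delta(s)}.
$$
For the other $y$ we use $|\Gamma^\varepsilon|\leq C/\delta(s)$ at both endpoints. Thus
\begin{equation}\label{eq:osc}
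 |\Gamma^\varepsilon(x,y)-\Gamma^\varepsilon(x',y)|
 \leq C\gamma\,\pp(x_j,y_j)+\frac C{\delta(x_j)}\one_{\{|x-y|<\gamma\delta(x_j)\}}.
\end{equation}
On the support of the last kernel, $\delta(x_j)\approx\delta(y_j)$. Since $\theta(\mu)\leq1$, its integrals in $x$ and in $y$ are at most $C\gamma$. By the Schur test and Step~1, the right side of \eqref{eq:osc} has operator norm at most $C_q\gamma$.

Let $l\geq n$, and let $x$ belong to a cell of generation $k+1+l$ inside $R$. By Lemma~\ref{lem:diam} and \eqref{eq:child}, this cell has diameter at most $6\Lambda q^{2l}\delta(x_j)$. Take $\gamma=\sqrt{6\Lambda}\,q^l$, with $l$ so large that $\gamma\leq1/4$, and average \eqref{eq:osc} over $x'$ in the cell. The kernel of $(I-E_{k+1+l})\Gamma^\varepsilon$ vanishes when $x$ lies in no such cell. This proves the second bound in \eqref{eq:smooth} for large $l$. For the remaining $l$ it follows from the first.
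\end{proof}

\section{The commutator inequality}\label{sec:ineq}

The kernel of $[x_j,A]$ is the $j$th component of
$$
 K(x,y)=(x-y)\,a(x,y).
$$
Assume that $\com(A)=1$. The Schmidt decomposition gives $K_j(x,y)=\langle u_j(x),v_j(y)\rangle_{\ell^2}$, where $u_j,v_j\in L^2(\mu;\ell^2)$ and $\|u_j\|^2=\|v_j\|^2=\|[x_j,A]\|_{\Cone}$. Put $u=(u_1,\dots,u_n)$ and $v=(v_1,\dots,v_n)$, so that $\|u\|=\|v\|=1$. For $\xi,\eta\in(\ell^2)^n$, let $\{\xi,\eta\}\in\C^n$ have components $\langle\xi_j,\eta_j\rangle$. Then $|\{\xi,\eta\}|\leq|\xi||\eta|$ and $K(x,y)=\{u(x),v(y)\}$. Define
$$
 K^{(m)}(x,y)=(E_m\otimes E_m)K(x,y)=\{E_mu(x),E_mv(y)\}.
$$

\subsection{Thin strips}

The next lemma is where we use that $K(x,y)$ is parallel to $x-y$. Its constant is independent of $q$.

\begin{lemma}\label{lem:thin}
Let $S\in\cS_k$ be a strip in direction $j$, and let $\kappa(x)=\mu(S)^{-1}\int_SK_j(x,y)\,d\mu(y)$. For $m>k$,
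$$
 \mu(S)^{1/2}\|E_m\kappa\|_{L^2(S)}\leq Cq\sum_{l\geq m}4^{m-l}\|K^{(l)}\|_{L^2(S\times S)}.
$$
The same estimate holds for $\kappa'(y)=\mu(S)^{-1}\int_SK_j(x,y)\,d\mu(x)$.
\end{lemma}

\begin{proof}
We have $K_j=\sigma\cdot K$, where
$$
 \sigma(x,y)=\frac{(x_j-y_j)(x-y)}{|x-y|^2},\qquad\sigma(x,x)=0.
$$
For a function $F$ on $S\times S$, put
$$
 [F]^2=\operatorname*{ess\,sup}_{x\in S}\frac1{\mu(S)}\int_S|F(x,y)|^2\,d\mu(y).
$$
By \eqref{eq:thin} and \eqref{eq:layer}, $[\sigma]^2\leq4/\Lambda$, so $[\sigma]\leq2q^{2n}$. For $l>k$, let $\sigma^{(l)}=(E_l\otimes E_l)\sigma$. Jensen's inequality gives $[\sigma^{(l)}]\leq[\sigma]$. We claim that
\begin{equation}\label{eq:sigma}
 [\sigma-\sigma^{(l)}]\leq Cq^{l-k},\qquad l>k.
\end{equation}
For $l-k<n$ this follows from the preceding bounds. Otherwise the cells of generation $l$ in $S$ have diameter at most $r=q^{2(l-k)}\mu(S)$. Since $|\sigma|\leq1$ and $|\nabla\sigma|\leq C/|x-y|$, we have $|\sigma-\sigma^{(l)}|\leq C\min(1,r/|x-y|)$. Now \eqref{eq:layer} proves \eqref{eq:sigma}.

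Write $\sigma=\sum_{l\geq m}F_l$, where $F_m=\sigma^{(m)}$ and $F_l=\sigma^{(l)}-\sigma^{(l-1)}$ for $l>m$. Then $[F_m]\leq2q$. For $l>m$ we have $[F_l]\leq Cq^{l-1-k}\leq Cq^{l-m}$. Since $q\leq1/4$, it follows that $[F_l]\leq Cq\,4^{m-l}$ for all $l\geq m$. Each $F_l$ is fixed by $E_l\otimes E_l$, and therefore
$$
 E_m\kappa=\sum_{l\geq m}E_m\Bigl(\frac1{\mu(S)}\int_SF_l(\cdot,y)\cdot K^{(l)}(\cdot,y)\,d\mu(y)\Bigr).
$$
By Cauchy--Schwarz in $y$, the $L^2(S)$ norm of the $l$th term is at most $\mu(S)^{-1/2}[F_l]\,\|K^{(l)}\|_{L^2(S\times S)}$. The proof for $\kappa'$ is symmetric.
\end{proof}

\begin{proposition}\label{prop:hardy}
If $q$ is small enough in terms of $n$, then
$$
 \sum_{k\geq0}\sum_{R\in\cR_k}\sum_{m>k}2^{k-m}\|K^{(m)}\|_{L^2(R\times R)}\leq C.
$$
\end{proposition}

\begin{proof}
For $m>k$, define
$$
 N_{k,m}=\sum_{S\in\cS_k}\|K^{(m)}\|_{L^2(S\times S)},\qquad
 B_{k,m}=\|(E_m-E_k)u\|\,\|(E_m-E_k)v\|.
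$$
Define $N_{k,m}'$ like $N_{k,m}$, with $\cR_k$ in place of $\cS_k$. By Cauchy--Schwarz, $N_{k,m}\leq1$ and $N'_{k,m}\leq1$.

Let $S\in\cS_p$ have direction $j$, and let $m>p$. On $S\times S$, with the notation of Lemma~\ref{lem:thin},
$$
 K_j^{(m)}(x,y)=\{E_mu(x)-u_S,\,E_mv(y)-v_S\}_j+E_m\kappa(x)+E_m\kappa'(y)-\kappa_S .
$$
Here $\kappa_S$ is the mean of $E_m\kappa$ on $S$. For any family of disjoint Borel sets $Q\subset S$, Cauchy--Schwarz gives
\begin{align*}
 \sum_Q\|K_j^{(m)}\|_{L^2(Q\times Q)}
 &\leq\|E_mu-u_S\|_{L^2(S)}\|E_mv-v_S\|_{L^2(S)}\\
 &\quad+\mu(S)^{1/2}\bigl(2\|E_m\kappa\|_{L^2(S)}+\|E_m\kappa'\|_{L^2(S)}\bigr).
\end{align*}
Since $u_S$ is the mean of $E_mu$ on $S$ and $E_pu$ is constant there, $\|E_mu-u_S\|_{L^2(S)}\leq\|(E_m-E_p)u\|_{L^2(S)}$. The same holds for $v$.

Now let $m>k\geq n$. Every member of $\cR_k$ or $\cS_k$ lies in one strip of $\cS_p$ for each $p=k-n,\dots,k-1$, and these values of $p$ account for all $n$ directions. Summing over strips and components and applying Lemma~\ref{lem:thin}, we obtain
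\begin{equation}\label{eq:recursion}
 \max(N_{k,m},N'_{k,m})\leq\sum_{p=k-n}^{k-1}\Bigl(B_{p,m}+Cq\sum_{l\geq m}4^{m-l}N_{p,l}\Bigr).
\end{equation}
Put
$$
 Z_k=\sum_{m>k}2^{k-m}\max(N_{k,m},N'_{k,m})\leq1,\qquad B_k=\sum_{m>k}2^{k-m}B_{k,m}.
$$
Orthogonality gives $\sum_k\|(E_{k+l}-E_k)u\|^2\leq l$, and likewise for $v$. Hence $\sum_kB_k\leq\sum_{l\geq1}l2^{-l}=2$. Multiply \eqref{eq:recursion} by $2^{k-m}\leq2^n2^{p-m}$ and sum over $m>k$. Since $\sum_{m\leq l}2^{p-m}4^{m-l}\leq2\cdot2^{p-l}$,
$$
 Z_k\leq2^n\sum_{p=k-n}^{k-1}(B_p+2CqZ_p),\qquad k\geq n.
$$
For every $M$ it follows that
$$
 \sum_{k\leq M}Z_k\leq n+n2^{n+1}+n2^{n+1}Cq\sum_{k\leq M}Z_k .
$$
Choose $q$ with $n2^{n+1}Cq\leq1/2$, absorb the last term, and let $M\to\infty$.
\end{proof}

From now on $q$ is fixed, so the constants $C_q$ depend only on $n$.

\subsection{Summation over the cells}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
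Multiplying $\mu$ by a constant, we may assume that $\theta(\mu)\leq1$. Replacing $A$ by $\overline gAf$, we may assume that $f=g=1$. If $\com(A)=0$, then $a=0$ almost everywhere, and if $\com(A)=\infty$ there is nothing to prove. So we may normalize $A$ by $\com(A)=1$ and $\iint a\geq0$. By \eqref{eq:sum}, it remains to prove that $\sum_k\sum_{R\in\cR_k}|I_R|\leq C$.

Fix $R\in\cR_k$ and write $\Gamma=\Gamma^\varepsilon$. Let $b=\Gamma\one_R$. Antisymmetry gives $\int_Rb\,d\mu=0$ and
\begin{align*}
 \iint_{R\times R}\Gamma\cdot K
 &=\iint_{R\times R}\Gamma(x,y)\cdot\{u(x)-u_R,v(y)-v_R\}\,d\mu\,d\mu\\
 &\quad+\int_Rb\cdot\{u,v_R\}\,d\mu-\int_Rb\cdot\{u_R,v\}\,d\mu .
\end{align*}

Each component $\Gamma_j$ is skew-adjoint, and $\Delta_m=\Delta_m(I-E_m)$. Thus \eqref{eq:smooth} implies
$$
 \|\Delta_{k+l}\Gamma_j\Delta_{k+l'}\|\leq Cq^{\max(l,l')}\leq Cq^{(l+l')/2},\qquad l,l'\geq0.
$$
This estimate also holds on $\ell^2$-valued functions. On $R$ we have $u-u_R=\sum_{l\geq0}\Delta_{k+l}u$, and similarly for $v$. This bounds the first term.

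For the second term, write $b=\sum_{l\geq0}\Delta_{k+l}b$, where $\|\Delta_{k+l}b\|\leq Cq^l\mu(R)^{1/2}$ by \eqref{eq:smooth}. In the pairing with $\Delta_{k+l}b$ we may replace $u$ by $E_{k+l+1}u$. For $m>k$, the function $\{E_mu(x),v_R\}$ is the mean of $K^{(m)}(x,\cdot)$ over $R$, so
$$
 \mu(R)^{1/2}\|\{E_mu,v_R\}\|_{L^2(R)}\leq\|K^{(m)}\|_{L^2(R\times R)}.
$$
The third term is treated in the same way. Letting $\varepsilon\to0^+$ in \eqref{eq:reproduce}, we find
$$
 |I_R|\leq C\sum_{l,l'\geq0}q^{(l+l')/2}\|\Delta_{k+l}u\|_{L^2(R)}\|\Delta_{k+l'}v\|_{L^2(R)}
 +C\sum_{m>k}q^{m-k}\|K^{(m)}\|_{L^2(R\times R)}.
$$
Sum over $R\in\cR_k$ and $k\geq0$. The first part contributes at most $C\|u\|\|v\|=C$, by Cauchy--Schwarz and orthogonality. The second contributes at most $C$ by Proposition~\ref{prop:hardy}.
\end{proof}

\section{Fourier averages and the length-continuous part}\label{sec:invariance}

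Let $\tau,\tau'$ be commuting tuples with spectral measures $P,P'$. Suppose that $W$ is bounded and that $L_j=T_j'W-WT_j$ is trace class for every $j$. Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
 \|e^{i\xi\cdot\tau'}W-We^{i\xi\cdot\tau}\|_{\Cone}\leq|\xi|\sum_j\|L_j\|_{\Cone},\qquad\xi\in\R^n.
\end{equation}
By Fourier inversion, $\phi(\tau')W-W\phi(\tau)\in\Cone$ for $\phi\in C_c^\infty(\R^n)$. Taking $\phi$ equal to one on the relevant part of $F'$ and zero on $F$, we obtain
\begin{equation}\label{eq:separated}
 P'(F')WP(F)\in\Cone\qquad\text{for disjoint closed sets }F,F'.
\end{equation}

In the next two lemmas $\theta(\mu)\leq1$, and $d,d'$ are finite. The first lemma combines Theorem~\ref{thm:ineq} with the Fourier representation of cutoffs in \cite[Section~3]{LSWWW}.

\begin{lemma}\label{lem:diagonal}
Let $Y:L^2(\mu;\C^d)\to L^2(\mu;\C^{d'})$ be bounded, with $\com(Y)<\infty$. There is a bounded measurable matrix function $M$ such that
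$$
 \|Yf-Mf\|_{L^1(\mu)}\leq C\,\com(Y)\|f\|_\infty,\qquad f\in L^\infty(\mu;\C^d).
$$
\end{lemma}

\begin{proof}
Let $\mathsf g$ be the standard Gaussian measure on $\R^n$, and put
$$
 Y_t=\int e^{it\xi\cdot x}\,Y\,e^{-it\xi\cdot x}\,d\mathsf g(\xi).
$$
Then $\|Y_t\|\leq\|Y\|$ and $\com(Y_t)\leq\com(Y)$. By \eqref{eq:duhamel}, $Y-Y_t$ is trace class. The kernel of $[x_j,Y_t]$ is that of $[x_j,Y]$ multiplied by $e^{-t^2|x-y|^2/2}$. Since $\mu$ has no atoms, $[x_j,Y_t]\to0$ in Hilbert--Schmidt norm as $t\to\infty$. A weak operator limit point of $Y_t$ therefore commutes with every $x_j$, and so it is multiplication by a matrix function $M$.

For bounded vector functions $f,g$, apply Theorem~\ref{thm:ineq} to the scalar operator $\varphi\mapsto g^*(Y-Y_t)(\varphi f)$. This gives
$$
 |\langle(Y-Y_t)f,g\rangle|\leq C\,\com(Y)\|f\|_\infty\|g\|_\infty .
$$
Pass to the limit and take the supremum over $\|g\|_\infty\leq1$.
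\end{proof}

\begin{lemma}\label{lem:leak}
Let $W$ be a contraction from $L^2(\mu;\C^d)$ to the space of $\tau'$, with $L_j=T_j'W-Wx_j\in\Cone$ for all $j$. If $\Omega$ is a Borel set, $|f|\leq1$, and $f=0$ on $\Omega$, then
$$
 \|P'(\Omega)Wf\|^2\leq C\sum_j\|P'(\Omega)L_j\|_{\Cone}.
$$
\end{lemma}

\begin{proof}
By inner regularity, we may assume that $\Omega$ is compact and that $f$ vanishes outside a compact set disjoint from $\Omega$. Define $W_0\varphi=P'(\Omega)W(\varphi f)$ for $\varphi\in L^2(\mu)$. This is a contraction, and it is trace class by \eqref{eq:separated}. The operator $\widetilde L_j=T_j'W_0-W_0x_j$ has trace norm at most $\|P'(\Omega)L_j\|_{\Cone}$, and
$$
 [x_j,W_0^*W_0]=W_0^*\widetilde L_j-\widetilde L_j^*W_0 .
$$
Apply Theorem~\ref{thm:ineq} to $\langle W_0^*W_01,1\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We may assume that both tuples act on $H$ and that $T_j-T_j'\in\Cone$. Let $\nu$ be a finite measure dominating $P$ and $P'$, and let $m,m'$ be their multiplicity functions with respect to $\nu$. Choose a Borel set $Z$ of zero length for which $\nu(Z)$ is maximal. Then $H_c=P(Z^c)H$, and the same holds for $\tau'$. We must show that $m=m'$ almost everywhere on $Z^c$.

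Suppose that this fails. By symmetry, there is an integer $p\geq0$ such that $m'=p<m$ on a subset of $Z^c$ of positive measure. By \eqref{eq:density}, $\Theta_\nu<\infty$ almost everywhere on $Z^c$. Lemma~\ref{lem:pieces} gives a compact subset $F$ and a constant $c>0$ such that $\mu=c\nu|_F$ is nonzero and $\theta(\mu)\leq1$. Identify $P'(F)H$ with $L^2(\mu;\C^p)$, so that $T_j'$ acts as $x_j$. Choose an isometry $V:L^2(\mu;\C^{p+1})\to H$ with $T_jV=Vx_j$. Then $L_j=T_j'V-Vx_j$ is trace class, and
$$
 Y=P'(F)V:L^2(\mu;\C^{p+1})\to L^2(\mu;\C^p)
$$
is a contraction with $\com(Y)<\infty$.

\emph{Step 1: asymptotic isometry.} Let $F_0\subset F$ be compact. Let $f_k\to0$ weakly, with $|f_k|\leq1$ and $f_k=0$ outside $F_0$. We claim that
\begin{equation}\label{eq:isometry}
 \|\one_{F_0}Yf_k\|-\|f_k\|\to0 .
\end{equation}
Put $\Omega_r=\{x:0<\dist(x,F_0)<r\}$. By \eqref{eq:separated}, the operator $P'(\{\dist(\cdot,F_0)\geq r\})V\one_{F_0}$ is compact. Hence Lemma~\ref{lem:leak} gives
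$$
 \limsup_k\|P'(F_0^c)Vf_k\|^2\leq C\sum_j\|P'(\Omega_r)L_j\|_{\Cone}.
$$
The right side tends to zero with $r$, because $P'(\Omega_r)\to0$ strongly and $L_j\in\Cone$. Since $V$ is an isometry, \eqref{eq:isometry} follows.

\emph{Step 2: continuous kernels.} The matrix kernel of $[x_j,Y]$ has the form $K_j(x,y)=u_j(x)v_j(y)^*$. Here $u_j$ and $v_j$ are square integrable functions whose values are Hilbert--Schmidt maps from $\ell^2$ to $\C^p$ and $\C^{p+1}$, respectively. By Lusin's theorem, we may shrink $F$ so that all $u_j,v_j$ are continuous on $F$ and $F=\supp\mu$. The identity $[x_l,[x_j,Y]]=[x_j,[x_l,Y]]$ and continuity give
\begin{equation}\label{eq:parallel}
 (x_l-y_l)K_j(x,y)=(x_j-y_j)K_l(x,y)\qquad\text{for all }x,y\in F.
\end{equation}
Fix $z\in F$. Let $F_r=F\cap B(z,r)$, which has positive measure, and let $Y_r=\one_{F_r}Y\one_{F_r}$.

\emph{Step 3: some $K_j(z,z)$ is nonzero.} We may suppose that $j=1$. For small $r$, \eqref{eq:parallel} shows that $x\mapsto x_1$ is bi-Lipschitz on $F_r$. The image of $\mu|_{F_r}$ then has bounded density on $\R$. Thus multiplication by $x_1$ on $L^2(\mu|_{F_r};\C^d)$ is absolutely continuous, with uniform multiplicity $d$. By Pearson's theorem, $e^{itx_1}Y_re^{-itx_1}$ converges strongly to an operator intertwining these multiplication operators. For bounded $f$, the functions $e^{-itx_1}f$ tend weakly to zero. By \eqref{eq:isometry}, the limit is an isometry. This is impossible, since its domain has multiplicity $p+1$ and its target has multiplicity $p$.

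\emph{Step 4: all $K_j(z,z)$ vanish.} In this case
$$
 K_j(x,y)=\bigl(u_j(x)-u_j(z)\bigr)v_j(y)^*+u_j(z)\bigl(v_j(y)-v_j(z)\bigr)^*.
$$
Given $\varepsilon>0$, continuity lets us choose $r$ with $\com(Y_r)\leq\varepsilon\mu(F_r)$. Apply Lemma~\ref{lem:diagonal} to $Y_r$ and $\mu|_{F_r}$. The resulting matrix $M(x)$ has size $p\times(p+1)$, so there is a measurable unit vector field $w$ on $F_r$ with $Mw=0$. Since $\mu$ has no atoms, there are unimodular functions $\varphi_k$ on $F_r$ that tend weakly to zero. For $f_k=\varphi_kw$,
$$
 \|Y_rf_k\|_{L^1}\leq C\varepsilon\mu(F_r).
$$
Hence the set $G_k=\{|Y_rf_k|>1/2\}$ has measure at most $C\varepsilon\mu(F_r)$. Lemma~\ref{lem:leak}, with $W=Y_r$ and $\Omega=G_k$, gives
$$
 \|\one_{G_k}Y_rf_k\|\leq\|\one_{G_k}f_k\|+\|\one_{G_k}Y_r(\one_{G_k^c}f_k)\|\leq C\sqrt{\varepsilon\mu(F_r)} .
$$
Therefore $\|Y_rf_k\|\leq(\tfrac12+C\sqrt\varepsilon)\|f_k\|$, while $\|f_k\|^2=\mu(F_r)$ for all $k$. For small $\varepsilon$ this contradicts \eqref{eq:isometry}.
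\end{proof}

\section{Length and diagonalization}\label{sec:length}

\subsection{The quasicentral modulus}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
The upper bound is the covering argument of \cite{V1}. We may assume that the sum is finite and that the summands are indexed by positive integers. Fix $N$. For each $\alpha\leq N$, choose finitely many disjoint Borel sets $Q$ of positive $\nu_\alpha$-measure and diameter at most $1/N$. We can arrange that they cover all but $1/N$ of the mass of $\nu_\alpha$ and that $\sum_Q\diam Q\leq\ell(\nu_\alpha)+N^{-2}$. Let $A_N$ be the projection onto the span of all the functions $\one_Q\in L^2(\nu_\alpha)$, $\alpha\leq N$. Testing on continuous functions shows that $A_N\to I$ strongly. Each $Q$ contributes at most $2\diam Q$ to $\|[T_j,A_N]\|_{\Cone}$. This proves the upper bound.

For the lower bound, let $\mu_1,\dots,\mu_N$ satisfy $\theta(\mu_\beta)\leq1$, and suppose that $\bigoplus_\beta L^2(\mu_\beta)$ is a reducing part of $\tau$. The trace norms of the diagonal blocks of an operator sum to at most its trace norm. Apply Theorem~\ref{thm:ineq}, with $f=g=1$, to the diagonal blocks of a sequence $A_m\to I$. We obtain
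\begin{equation}\label{eq:masses}
 \sum_\beta\mu_\beta(\R^n)\leq Ck_1(\tau).
\end{equation}
The same estimate then holds for countable families.

Let $F_{\alpha,l}=\{2^l\leq\Theta_{\nu_\alpha}<2^{l+1}\}$ for $l\in\mathbb Z$. By Lemma~\ref{lem:pieces}, the restriction of $2^{-l-2}\nu_\alpha$ to $F_{\alpha,l}$ is a sum of mutually singular measures with $\theta\leq1$. Using all these measures in \eqref{eq:masses} and applying \eqref{eq:density}, we get
$$
 \sum_{\alpha,l}\Hone(F_{\alpha,l})\leq C\sum_{\alpha,l}2^{-l}\nu_\alpha(F_{\alpha,l})\leq Ck_1(\tau).
$$
If some $\nu_\alpha$ gives positive mass to $\{\Theta_{\nu_\alpha}=0\}$, the same construction on that set with $l\to-\infty$ shows that $k_1(\tau)=\infty$. Otherwise each $\nu_\alpha$ is carried by $\bigcup_lF_{\alpha,l}$ together with $\{\Theta_{\nu_\alpha}=\infty\}$. The latter set has zero length, and the lower bound follows.
\end{proof}

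\subsection{Diagonalization and classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
The spectral measure of a diagonal tuple is carried by a countable set. If $\tau$ is a trace class perturbation of such a tuple, part (a) gives $H_c=0$. Since $H$ is separable, $P$ is then carried by one set of zero length. Conversely, this condition gives $k_1(\tau)=0$ by Theorem~\ref{thm:modulus}, and Proposition~\ref{prop:voiculescu} applies. This proves (b).

Necessity in (c) is part (a). For sufficiency, let $\Sigma$ be the common spectrum. Let $\kappa$ be a diagonal tuple whose eigenvalues are dense in $\Sigma$ and have infinite multiplicity, and list them with multiplicity as $\lambda_1,\lambda_2,\dots$. Each $P(B(\lambda_k,2^{-k}))$ has infinite rank, so we can choose an orthonormal sequence whose $k$th vector lies in the range of this projection. Splitting off its closed span shows that $\tau\sim\kappa\oplus\tau''$ for some tuple $\tau''$, which need not commute. Since $\kappa\oplus\kappa$ is unitarily equivalent to $\kappa$, we have $\tau\sim\tau\oplus\kappa$. By Theorem~\ref{thm:modulus} and Proposition~\ref{prop:voiculescu}, $\tau_s\oplus\kappa\sim\kappa$. Hence $\tau\sim\tau_c\oplus\kappa$, and in the same way $\tau'\sim\tau_c'\oplus\kappa$.
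\end{proof}

\subsection{A commutator equation and an example}

\begin{corollary}\label{cor:dual}
Let $\mu$ be a finite measure with compact support in $\R^n$. The equation
$$
 \sum_{j=1}^n[X_j,x_j]=\langle\,\cdot\,,1\rangle1
$$
has a solution in bounded operators on $L^2(\mu)$ if and only if $\theta(\mu)<\infty$. The least possible value of $\max_j\|X_j\|$ is comparable to $\theta(\mu)$.
\end{corollary}

\begin{proof}
The equation is equivalent to
$$
 \langle A1,1\rangle=\sum_j\Tr\bigl(X_j[x_j,A]\bigr)\qquad\text{for all }A\text{ of finite rank}.
$$
If $\theta(\mu)<\infty$, Theorem~\ref{thm:ineq}, the Hahn--Banach theorem and trace duality give such $X_j$ with norms at most $C\theta(\mu)$. Conversely, let $A$ be the projection onto $\one_{B(x,r)}$. Then $\langle A1,1\rangle=\mu(B(x,r))$ and $\|[x_j,A]\|_{\Cone}\leq2r$. Hence $\theta(\mu)\leq2n\max_j\|X_j\|$.
\end{proof}

Let $F\subset[0,1]$ be the Cantor set obtained by keeping the two outer quarters at each step. Let $\mu$ be length on the four-corner set $F\times F\subset\C$, so that $0<\mu(\C)<\infty$, and let $N$ be multiplication by $z$ on $L^2(\mu)$. The real and imaginary parts of $N$ have spectrum $F$, a set of Lebesgue measure zero. Each of them is therefore diagonal modulo the trace class. By Theorem~\ref{thm:main}, $N$ itself is not, and $N$ is unitarily equivalent to a direct summand of every normal operator that differs from it by a trace class operator.

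\end{document}
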